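\documentclass[a4paper,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{Prethermal Time Crystals in Long-Range Quantum Spin Systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an isolated quantum spin system with Hamiltonian $H=N+\varepsilon P$ can be a prethermal time crystal. For the transverse-field Ising chain with couplings $|x-y|^{-\alpha}$, $1<\alpha<2$, the prethermal Gibbs state at low positive temperature spontaneously breaks the emergent $U(1)$ symmetry. Its magnetization oscillates without damping up to times $e^{c/\varepsilon}$, in the thermodynamic limit. This persists under all weak finite-range perturbations that respect translations and reflections. We prove the analogous statement on period doubling in kicked systems. No thermalization hypothesis and no light cone are used. The main tool is an infrared bound that does not require reflection positivity. It also proves spontaneous magnetization at positive temperature for the quantum Heisenberg ferromagnet on $\ZZ^d$ with $d<\alpha<d+1$.
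\end{abstract}

\tableofcontents

\section{Introduction and main results}

A many-body system with a large separation of energy scales can stay out of equilibrium for a very long time. Let $H=N+\varepsilon P$, where $N$ is a sum of on-site terms with integer spectrum. Abanin, De Roeck, Ho and Huveneers \cite{ADHH} constructed two commuting operators $\mathcal N$ and $\mathcal Z$ that are almost conserved for nearly exponentially long times. Gallone \cite{Gal} recently obtained the timescale $e^{c/\varepsilon}$. Periodically driven systems obey similar bounds \cite{ADHH,KMS}.

Much of the interest in these theorems comes from a further prediction. Since $\mathcal N$ generates a symmetry that $H$ does not have, the prethermal regime should support phases of matter with no counterpart in equilibrium. Else, Bauer and Nayak \cite{EBN} argued that spontaneous breaking of this $U(1)$ symmetry gives a \emph{continuous time crystal}: an isolated system whose order parameter oscillates for an exponentially long time. In true equilibrium this is excluded, at least for short-range forces \cite{WO}. In a kicked system the emergent symmetry is $\ZZ_2$, and breaking it gives period doubling. Machado et al.\ \cite{Mac} predicted that this occurs in one dimension for couplings $|x-y|^{-\alpha}$ with $1<\alpha<2$. Trapped-ion experiments have observed both period doubling \cite{Kyp} and $U(1)$ order \cite{Feng} in long-range chains.

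Quasi-conservation laws do not by themselves imply these predictions. Two more facts are needed: the effective Hamiltonian must break the symmetry, and the ordered state must survive under the true dynamics. For discrete symmetries and short-range forces in $d\ge2$, quantum Pirogov--Sinai theory \cite{BKU,DFF} and Lieb--Robinson bounds are available for this purpose; see \cite{YSL,YL} for related results on metastability. For the systems above, both facts present difficulties.

The first difficulty is that the standard proof of continuous symmetry breaking uses reflection positivity \cite{DLS,FILS}. A normal form produces many-body corrections that do not preserve this property. The property fails even for the quantum Heisenberg ferromagnet \cite{Speer}. The classical results for long-range chains \cite{Dyson,KP} rest on correlation inequalities, which are equally sensitive to the form of the interaction. The second difficulty is that there is no polynomial light cone for $d<\alpha<2d$ \cite{Tran}. Accordingly, \cite{Mac} controls local observables for exponentially long times only when $\alpha>2d$, and assumes equilibration to an ordered state.

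We resolve both difficulties for $d<\alpha<d+1$. We prove that ferromagnetic order is an open condition in this range, for discrete and continuous symmetries alike. We then replace the light cone by a free energy argument. To our knowledge, this is the first unconditional proof of a continuous prethermal time crystal, and of a discrete one in a long-range chain at positive temperature.

\paragraph{Notation.}
The letters $C,c$ denote positive constants that are independent of $\varepsilon$ and of the volume. We write $\mathsf S(\rho)$ for the von Neumann entropy and $\sigma^1,\sigma^2,\sigma^3$ for the Pauli matrices. The norm $|x|$ is Euclidean, and $\diam$ refers to the lattice distance.

\subsection{Setting and main results}

Fix $d\geq1$ and $0<s<1$, and set $\alpha=d+s$ and $J(x)=|x|^{-\alpha}$ for $x\neq0$. Each site of $\ZZ^d$ carries a copy of $\mathbb C^q$, and $\Lambda=\ZZ^d\cap[-L,L]^d$.

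An \emph{interaction} is a translation covariant family $A=(A_S)$, where $S\subset\ZZ^d$ is finite and nonempty and $A_S$ acts on $S$. The sets $S$ need not be connected. We put $A_\Lambda=\sum_{S\subset\Lambda}A_S$. We call $A$ \emph{symmetric} if its terms are self-adjoint and it is covariant under each reflection $x_i\mapsto-x_i$. With $w_\ell(S)=1+\ell^s\min\{1,\diam S/\ell\}$, define
\[
\|A\|_\kappa=\sum_{S\ni0}e^{\kappa|S|}\|A_S\|_\op,\qquad
\|A\|_{\kappa,s}=\sup_{\ell\ge1}\sum_{S\ni0}e^{\kappa|S|}w_\ell(S)\|A_S\|_\op,
\]
\[
|A|_s=\sum_{S\ni0}(1+\diam S)^s\|A_S\|_\op .
\]
Then $\|A_\Lambda\|_\op\le|\Lambda|\,\|A\|_0$. A pair interaction of size $J$ has finite norm $\|\cdot\|_{\kappa,s}$, while finiteness of $|\cdot|_s$ requires slightly faster decay. If $A$ depends on time, we replace $\|A_S\|_\op$ by its supremum over time.

An \emph{equilibrium state} of $\Phi$ at temperature $T\geq0$ is a minimizer of
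\[
f(\omega)=e(\omega)-T\mathsf s(\omega),\qquad e(\omega)=\sum_{S\ni0}|S|^{-1}\omega(\Phi_S),
\]
among translation invariant states on $\ZZ^d$. Here $\mathsf s$ is the entropy density. We use the following standard facts \cite[Section 6.2]{BR}. The function $\mathsf s$ is affine and upper semicontinuous, and $\mathsf s(\omega)\le\mathsf S(\omega|_B)/|B|$ for every cube $B$. The minimum of $f$ is the limit of the free energies per site of $\Phi_\Lambda$. Extreme equilibrium states exist and are ergodic under translations.

A \emph{ferromagnet} is an interaction $\Phi=\Phi^O+V$, where $V$ is symmetric, $|V|_s<\infty$, and $\Phi^O$ is the pair interaction
\[
\Phi^O_{\{x,y\}}=-J(x-y)\,O_x\cdot O_y,\qquad O_x\cdot O_y=\sum_{a=1}^\nu O^a_xO^a_y .
\]
Here $O^1,\dots,O^\nu$ are Hermitian $q\times q$ matrices, which need not commute. There is no sign or smallness condition on $V$. A translation invariant state defines a positive measure $\mu_\omega$ on $(-\pi,\pi]^d$ by
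\[
g(x):=\omega(O_0\cdot O_x)=\int e^{\ii k\cdot x}\,d\mu_\omega(k).
\]
The atom $\mu_\omega(\{0\})$ is the mean square magnetization per site. It equals $\sum_a\omega(O^a_0)^2$ when $\omega$ is ergodic. We say that $\Phi$ is \emph{ordered at temperature $T$} if
\[
\mathsf Q(\Phi,T):=\inf\{\mu_\omega(\{0\}):\ \omega\text{ an equilibrium state of $\Phi$ at temperature }T\}>0 .
\]

Let $N=\sum_{x\in\Lambda}N_x$, where the $N_x$ are copies of one Hermitian matrix with integer spectrum. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $H=N+\varepsilon P_\Lambda$, where $P$ is symmetric and $\|P\|_{\kappa,s}<\infty$ for some $\kappa>0$. Assume that
\[
\bar P=\frac1{2\pi}\int_0^{2\pi}e^{\ii Nt}Pe^{-\ii Nt}\,dt
\]
is a ferromagnet that is ordered at temperature $T\ge0$. Assume also that, for some $\theta$, one has $e^{\ii N\theta}O^a_xe^{-\ii N\theta}=-O^a_x$ for all $a$. Then there are $m_0,c,C,\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$ there are an index $a$ and, for each $\Lambda$, self-adjoint operators $\mathcal N,\mathcal Z$ such that:
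\begin{itemize}
\item[(i)] \emph{Emergent symmetry:} $\mathcal N$ has integer spectrum, $[\mathcal N,\mathcal Z]=0$, and
\[
\|\mathcal N-N\|_\op+\|\mathcal Z-\bar P_\Lambda\|_\op\le C\varepsilon|\Lambda|,\qquad
\|H-\mathcal N-\varepsilon\mathcal Z\|_\op\le Ce^{-c/\varepsilon}|\Lambda| .
\]
\item[(ii)] \emph{Spontaneous symmetry breaking:} let $M=\sum_{x\in\Lambda}O^a_x$, and let $\rho_h$ be the Gibbs state of $\mathcal Z-hM$ at temperature $T$. For every $h>0$,
\begin{equation}\label{eq:ssb}
\liminf_{L\to\infty}|\Lambda|^{-1}\Tr\rho_hM\ge m_0 .
\end{equation}
\item[(iii)] \emph{Undamped oscillations:} if $0<h\le e^{-c/\varepsilon}$, then for every $\Lambda$ and every self-adjoint interaction $A$,
\[
\frac1{|\Lambda|}\Big|\Tr\rho_h\big(e^{\ii Ht}A_\Lambda e^{-\ii Ht}-e^{\ii Nt}A_\Lambda e^{-\ii Nt}\big)\Big|\le C\varepsilon\|A\|_\kappa,\qquad |t|\le e^{\frac{c}{3\varepsilon}} .
\]
In particular, in this time interval the magnetization per site at time $n\theta$ equals $(-1)^n|\Lambda|^{-1}\Tr\rho_hM+O(\varepsilon)$.
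\end{itemize}
\end{theorem}

At $T=0$, the Gibbs state means the normalized ground state projection.

For the driven case, let $u$ be a tensor product of identical on-site unitaries with $u^2=1$. Let $P(t)$, $0\le t<\pi$, be a measurable family of symmetric interactions with $\|P\|_{\kappa,s}<\infty$ for some $\kappa>0$. The Floquet operator is $U_F=u\,U(\pi)$, where $\ii\partial_tU=\varepsilon P_\Lambda(t)U$ and $U(0)=1$. Thus $\varepsilon$ is proportional to the inverse driving frequency, and $P(t)$ may include errors in the kick $u$.

\begin{theorem}\label{thm:floquet}
Assume that $\bar P=\frac1{2\pi}\int_0^\pi(P(t)+uP(t)u)\,dt$ is a ferromagnet that is ordered at temperature $T\ge0$, and that $uO^a_xu=-O^a_x$ for all $a$. Then there are $m_0,c,C,\varepsilon_0>0$ with the following property. For $0<\varepsilon<\varepsilon_0$ there are an index $a$ and self-adjoint operators $\mathcal Z$ with $\|\mathcal Z-\bar P_\Lambda\|_\op\le C\varepsilon|\Lambda|$ for which \eqref{eq:ssb} holds. Moreover, if $0<h\le e^{-c/\varepsilon}$, then
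\[
\frac1{|\Lambda|}\big|\Tr\rho_hU_F^{-n}MU_F^{n}-(-1)^n\Tr\rho_hM\big|\le C\varepsilon,\qquad 0\le n\le e^{\frac c{3\varepsilon}} .
\]
\end{theorem}

The next theorem is the main step in the proofs. It also verifies the ordering hypothesis for open sets of models.

\begin{theorem}\label{thm:order}
Let $d\ge1$ and $d<\alpha<d+1$.
\begin{itemize}
\item[(i)] \emph{Stability of order:} if a ferromagnet $\Phi$ is ordered at temperature $T\geq0$, there is $\delta>0$ such that
\[
\mathsf Q(\Phi+W,T')\ge\tfrac12\mathsf Q(\Phi,T)
\]
for all symmetric $W$ with $|W|_s\le\delta$ and all $T'\geq0$ with $|T'-T|\le\delta$.
\item[(ii)] \emph{Examples:} the following models, with $V=0$, are ordered at $T=0$, and hence at all small $T>0$:
\begin{itemize}
\item[(a)] the Ising model, $O=\sigma^3$;
\item[(b)] the quantum Heisenberg ferromagnet of any spin $\mathsf j$, $O=(S^1,S^2,S^3)$;
\item[(c)] the quantum XY model, $O=(S^1,S^2)/\mathsf j$, for $\mathsf j\ge\mathsf j_0(d,s)$;
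\item[(d)] the spin-$\frac12$ XY chain, $d=1$ and $O=(\sigma^1,\sigma^2)$.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{remark}\textbf{}
\begin{itemize}
\item[(i)] The hypotheses of Theorems \ref{thm:main} and \ref{thm:floquet} survive the addition to $P$ of any weak symmetric finite-range interaction, by Theorem \ref{thm:order}(i). The perturbation need not commute with $N$ or $u$.
\item[(ii)] Each bound is uniform in $h$, so the symmetry breaking is spontaneous: one may send $L\to\infty$ and then $h\to0$.
\item[(iii)] For $d=1$ and $T>0$ the range $1<\alpha<2$ is optimal up to the endpoint. If $\alpha>2$ and $V$ has finite range, the equilibrium state is unique \cite{Araki}, so no symmetry is broken.
\item[(iv)] We know of no earlier proof of order at $T>0$ in case (b). Theorem \ref{thm:order} also gives Bose--Einstein condensation for hard-core bosons on a chain with hopping $|x-y|^{-\alpha}$ at a small nonzero chemical potential, where reflection positivity is not available.
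\item[(v)] Theorem \ref{thm:main}(iii) holds for every initial state whose $\mathcal Z$-free energy per site is within $Ce^{-c/\varepsilon}$ of the minimum. We do not prove that other states, such as product states, relax to these. We also do not treat $\alpha\ge d+1$, or interactions that break translation or reflection invariance.
\end{itemize}
\end{remark}

\subsection{An application: the Ising chain in a strong magnetic field}

Let $d=1$ and $1<\alpha<2$. Consider the long-range version of the model discussed in \cite{Gal},
\[
H=\sum_{x\in\Lambda}\sigma^3_x-\varepsilon\sum_{x<y}\frac{\sigma^1_x\sigma^1_y}{|x-y|^\alpha}+\varepsilon\lambda V_\Lambda ,
\]
where $V$ is any symmetric finite-range interaction. With $N=\sum_x\sigma^3_x$ we have
\[
\bar P_\Lambda=-\frac12\sum_{x<y}\frac{\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y}{|x-y|^\alpha}+\lambda\bar V_\Lambda .
\]
By Theorem \ref{thm:order}, $\bar P$ is ordered when $T$ and $|\lambda|$ are small. Theorem \ref{thm:main} applies with $\theta=\pi/2$. For small $\varepsilon$, $0<h\le e^{-c/\varepsilon}$ and all large $L$, it gives
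\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\Tr\rho_he^{\ii Ht}\sigma^1_xe^{-\ii Ht}=r\cos(2t+\varphi)+O(\varepsilon),\qquad|t|\le e^{\frac c{3\varepsilon}} .
\]
The amplitude $r$ is bounded below independently of $\varepsilon$, $h$ and $L$. The oscillation thus outlives the interaction time $1/\varepsilon$ by an exponential factor, although $H$ is not assumed to have any internal symmetry.

Similarly, Theorem \ref{thm:floquet} applies with $u=\prod_x\sigma^1_x$ to the kicked chain with couplings $-|x-y|^{-\alpha}\sigma^3_x\sigma^3_y$, weak fields in any direction and weak symmetric finite-range perturbations. This is the setting of \cite{Mac}.

\section{Normal form}

In a rotating frame, both problems become $2\pi$-periodic drives of size $\varepsilon$. We average such a drive by the iteration of \cite{ADHH,EBN}, with the equal step sizes used in \cite{Gal}. Versions for long-range forces appear in \cite{KMS,Mac}. The point specific to our problem is the norm in which the effective interaction is close to $\bar P$. The corrections have size $\varepsilon$ and may decay as slowly as $J$, so each dyadic length scale contributes $O(\varepsilon)$ to $|\cdot|_s$. We can therefore keep $\eta/\varepsilon$ scales, with $\eta$ small, and the remaining ones are exponentially weak.

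\subsection{Conjugation and iteration}

Define the commutator of two interactions by
\[
[A,A']_S=\sum_{S_1\cup S_2=S,\ S_1\cap S_2\ne\varnothing}[A_{S_1},A'_{S_2}].
\]
Then $[A,A']_\Lambda=[A_\Lambda,A'_\Lambda]$ for every $\Lambda$. We write $\ad_GA=[G,A]$.

\begin{lemma}\label{lem:comm}
For $0<\delta\le\kappa$,
\begin{equation}\label{eq:comm}
\|[G,A]\|_{\kappa-\delta}\le\frac4{e\delta}\|G\|_\kappa\|A\|_\kappa .
\end{equation}
If $8\|G\|_\kappa\le\delta$ and $|v|\le1$, then
\begin{equation}\label{eq:conj}
\|e^{\ii v\ad_G}A-A\|_{\kappa-\delta}\le\frac8\delta\|G\|_\kappa\|A\|_\kappa .
\end{equation}
Both statements also hold for the norms $\|\cdot\|_{\kappa,s}$.
\end{lemma}

\begin{proof}
If $S_1$ and $S_2$ intersect, then $\diam(S_1\cup S_2)\le\diam S_1+\diam S_2$, so $w_\ell(S_1\cup S_2)\le w_\ell(S_1)w_\ell(S_2)$. In the sum over pairs with $0\in S_1$, summing over $S_2$ produces a factor $|S_1|\le e^{\delta|S_1|}/(e\delta)$ times the norm of $A$. The pairs with $0\in S_2$ are treated in the same way. This proves \eqref{eq:comm} for both families of norms. Applying it $j$ times with loss $\delta/j$, and using $(j/e)^j\le j!$, we get
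\[
\|\ad_G^jA\|_{\kappa-\delta}\le j!\,(4\|G\|_\kappa/\delta)^j\|A\|_\kappa .
\]
Summing the exponential series gives \eqref{eq:conj}.
\end{proof}

\begin{lemma}\label{lem:nf}
Let $P(t)$ be a measurable $2\pi$-periodic family of symmetric interactions with $\|P\|_{\kappa,s}<\infty$ and time average $\bar P$. Let $U(t)$ be the propagator of $\varepsilon P_\Lambda(t)$, and let $\delta>0$. There are $c,C>0$ such that, for small $\varepsilon$, there exist symmetric interactions $Z$ and $R(t)$, independent of $\Lambda$, and unitaries $Y(t)$ with the following properties.
\begin{itemize}
\item[(i)] $Y(t)U(t)Y(0)^*$ is the propagator of $\varepsilon(Z+R(t))_\Lambda$.
\item[(ii)] $|Z-\bar P|_s\le\delta$, $\|Z-\bar P\|_{\kappa/2}\le C\varepsilon$ and $\|R\|_{\kappa/2}\le Ce^{-c/\varepsilon}$.
\item[(iii)] $\|Y(t)A_\Lambda Y(t)^*-A_\Lambda\|_\op\le C\varepsilon\|A\|_{\kappa/2}|\Lambda|$ for every interaction $A$.
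\item[(iv)] Suppose that $u$ is a product of identical on-site unitaries and $P_S(t+\theta)=u^*P_S(t)u$ for all $S,t$. Then $u^*Z_Su=Z_S$ and $Y(t+\theta)=u^*Y(t)u$.
\end{itemize}
\end{lemma}

\begin{proof}
Start from $Z_0=0$ and $R_0=P$. Let $G_n(t)$ be the periodic primitive of $\varepsilon(R_n(t)-\bar R_n)$ with zero mean. Multiplying the propagator of $\varepsilon(Z_n+R_n)$ on the left by $e^{\ii G_n(t)}$ changes the generator to $\varepsilon(Z_{n+1}+R_{n+1})$, where $Z_{n+1}=Z_n+\bar R_n$ and
\[
R_{n+1}=(e^{\ii\ad_{G_n}}-1)(Z_n+R_n)-\int_0^1(e^{\ii v\ad_{G_n}}-1)(R_n-\bar R_n)\,dv .
\]
These operations preserve symmetric interactions and the covariance in (iv).

Put $p=\|P\|_{\kappa,s}$, which we may assume positive, and $n_*=\lfloor\kappa/(128e\pi p\varepsilon)\rfloor$. Let $\delta_0=\kappa/4$ and $\delta_n=\kappa/(4n_*)$ for $1\le n\le n_*$. Set $\kappa_0=\kappa$ and $\kappa_{n+1}=\kappa_n-\delta_n$, so that $\kappa_{n_*+1}=\kappa/2$. Write $r_n,z_n$ for the norms $\|\cdot\|_{\kappa_n,s}$ of $R_n,Z_n$. We have $\|G_n\|_{\kappa_n,s}\le2\pi\varepsilon r_n$, so \eqref{eq:conj} gives
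\[
r_{n+1}\le\frac{16\pi\varepsilon}{\delta_n}\,r_n(z_n+3r_n)\qquad\text{provided that }16\pi\varepsilon r_n\le\delta_n .
\]
Hence $r_1\le C\varepsilon$ and $Z_1=\bar P$. Suppose that $r_j\le r_1e^{1-j}$ for $1\le j\le n$. Then $z_n+3r_n\le p+5r_1\le2p$ for small $\varepsilon$. The choice of $n_*$ now guarantees the proviso and gives $r_{n+1}\le r_n/e$. By induction, $W=Z_{n_*+1}-\bar P$ satisfies
\[
\|W\|_{\kappa/2,s}\le C\varepsilon,\qquad r_{n_*+1}\le Ce^{-n_*},\qquad\sum_n\|G_n\|_{\kappa/2}\le C\varepsilon .
\]
Set $Y(t)=e^{\ii G_{n_*}(t)_\Lambda}\cdots e^{\ii G_0(t)_\Lambda}$. The left side of (iii) is at most $\sum_n\|[G_n(t),A]_\Lambda\|_\op$, so (iii) follows from \eqref{eq:comm}.

Finally, let $\ell_*=e^{\eta/\varepsilon}$, and write $W=W'+W''$, where $W'$ contains the terms with $\diam S\le\ell_*$. If $2^j\le\diam S<2^{j+1}$, then $(1+\diam S)^s\le2w_{2^j}(S)$. If $\diam S>\ell_*$, then $w_{\ell_*}(S)\ge\ell_*^s$. Therefore
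\[
|W'|_s\le(3+2\log_2\ell_*)\|W\|_{0,s}\le C(\varepsilon+\eta),\qquad\|W''\|_{\kappa/2}\le C\varepsilon e^{-s\eta/\varepsilon} .
\]
Fix $\eta$ so small that $C\eta\le\delta/2$. Then $Z=\bar P+W'$ and $R=R_{n_*+1}+W''$ have the required properties.
\end{proof}

\subsection{Stationarity without a light cone}

The next lemma is a quantitative use of passivity, in the sense of Pusz and Woronowicz \cite{PW}. If an observable changes at an appreciable rate in some state, the flow generated by that observable lowers the energy at constant entropy. This is impossible when the free energy is almost minimal.

In the setting of Lemma \ref{lem:nf}, put
\begin{equation}\label{eq:Z}
\mathcal Z=Y(0)^*Z_\Lambda Y(0),\qquad F(\rho)=\frac{\Tr\rho\mathcal Z-T\mathsf S(\rho)}{|\Lambda|},\qquad\Delta(\rho)=F(\rho)-\min F .
\end{equation}

\begin{lemma}\label{lem:stat}
For every state $\rho$ on $\Lambda$, every self-adjoint interaction $A$ and all $t$,
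\[
\frac1{|\Lambda|}\big|\Tr\rho\,\big(U(t)^*A_\Lambda U(t)-A_\Lambda\big)\big|\le C\varepsilon\|A\|_{\kappa/2}\Big(1+|t|\sqrt{\Delta(\rho)+(1+|t|)e^{-c/\varepsilon}}\Big).
\]
\end{lemma}

\begin{proof}
Assume $\|A\|_{\kappa/2}=1$. The state $\rho_t=Y(t)U(t)\rho U(t)^*Y(t)^*$ evolves with generator $\varepsilon(Z+R(t))_\Lambda$. Let $\Delta_t$ be its excess free energy per site with respect to $Z_\Lambda$. The entropy is constant and $\|[R,Z]\|_0\le Ce^{-c/\varepsilon}$, so
\[
\Delta_t\le\Delta(\rho)+C|t|e^{-c/\varepsilon}.
\]
Fix $t$ and set $\phi(v)=|\Lambda|^{-1}\Tr\rho_te^{\ii vA_\Lambda}Z_\Lambda e^{-\ii vA_\Lambda}$. Unitary conjugation preserves entropy, so $\phi(v)\ge\phi(0)-\Delta_t$ for all real $v$. By \eqref{eq:comm}, $|\phi''|\le\|[A,[A,Z]]\|_0\le C$. Thus $-\Delta_t\le v\phi'(0)+Cv^2/2$ for all $v$, which implies
\[
|\Lambda|^{-1}\big|\Tr\rho_t[Z,A]_\Lambda\big|=|\phi'(0)|\le\sqrt{2C\Delta_t} .
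\]
It follows that $|\Lambda|^{-1}|\partial_t\Tr\rho_tA_\Lambda|\le C\varepsilon(\sqrt{\Delta_t}+e^{-c/\varepsilon})$. Integrate in time, and remove $Y(t)$ and $Y(0)$ by Lemma \ref{lem:nf}(iii).
\end{proof}

\section{Infrared bound and long-range order}

We now show that an equilibrium state of a ferromagnet has little weight at small nonzero momenta. We compare it with a trial state obtained by restricting it to a cube of side $\ell$ and filling space with mirror images. The trial state has no magnetization waves much longer than $\ell$, and this gains an energy of order $\ell^{-s}$ per site. Cutting the short-range terms costs order $\ell^{-1}$, which is smaller because $s<1$.

The mirror images resemble those in chessboard estimates \cite{FILS} and in their use for mesoscopic functionals \cite{GLL}. Here they enter only through the variational principle, so $V$ needs reflection invariance but no positivity. For the mirror images to have matching magnetization profiles, we first measure a few spins. This device is the correlation rounding of Raghavendra and Tan \cite{RT}, used for quantum systems by Brand\~ao and Harrow \cite{BH}.

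Define
\[
b_\ell(V)=\sum_{S\ni0}\min\{1,\diam S/\ell\}\,\|V_S\|_\op .
\]
Since $0<s<1$, summation of two geometric series gives
\begin{equation}\label{eq:dyadic}
\sum_{j\ge0}2^{js}b_{2^j}(V)\le C|V|_s .
\end{equation}

\begin{proposition}\label{prop:ir}
Let $\omega$ be an equilibrium state of the ferromagnet $\Phi^O+V$ at temperature $T\geq0$. Put $\gamma=\frac{(d-s)(1-s)}{4(d+1)}$. For every integer $\ell\ge1$,
\[
\mu_\omega\Big(\Big\{\frac1{2\ell}<|k|_\infty\le\frac1\ell\Big\}\Big)\le C\Big(\ell^sb_\ell(V)+(1+\|V\|_0+T\log q)\,\ell^{-\gamma}\Big).
\]
The constant $C$ depends only on $d$, $s$, $\nu$ and an upper bound for the norms $\|O^a\|_\op$.
\end{proposition}

Until the end of its proof, all constants have only this dependence. We write $B=\{1,\dots,\ell\}^d$ and $\rho=\omega|_B$.

\subsection{Conditioning and reflection}

\begin{lemma}\label{lem:cond}
Let $1\le n\le2|B|^{1/2}$ be an integer. There are finitely many states $\rho_j$ on $B$, and probabilities $p_j$, such that
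\begin{gather}
\sum_jp_j\mathsf S(\rho_j)\ge\mathsf S(\rho)-Cn\log q,\qquad
\Big|\sum_jp_j\Tr\rho_j\Phi_B-\Tr\rho\Phi_B\Big|\le2n\|\Phi\|_0,\label{eq:cond1}\\
|B|^{-2}\sum_{x,y\in B}|D(x,y)|\le Cn^{-1/2},\qquad|D(x,y)|\le C .\label{eq:cond2}
\end{gather}
Here $m_j(x)=\Tr\rho_jO_x\in\mathbb R^\nu$ and $D(x,y)=g(x-y)-\sum_jp_j\,m_j(x)\cdot m_j(y)$.
\end{lemma}

\begin{proof}
Consider the single-site measurement that picks $a\in\{1,\dots,\nu\}$ uniformly and measures $O^a$. To its outcome $\xi$ assign the vector $o(\xi)\in\mathbb R^\nu$ whose $a$-th entry is $\nu$ times the observed eigenvalue, and whose other entries vanish. Measuring all sites in the state $\rho$ defines classical random variables $\xi_x$ and $o_x=o(\xi_x)$. They satisfy $|o_x|\le C$, and $\EE[o_x\cdot o_y]=g(x-y)$ for $x\ne y$.

For $X\subset B$ put
\[
o^X_x=\EE[o_x\mid\xi_X],\qquad\Psi(X)=|B|^{-1}\sum_{x\in B}\EE|o^X_x|^2 .
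\]
The function $\Psi$ is increasing and takes values in $[0,C]$. Start from the empty set and repeatedly add a site that increases $\Psi$ the most. Within $n$ steps we reach a set $X$, with $|X|\le n$, such that $\Psi(X\cup\{y\})-\Psi(X)\le C/n$ for all $y$. We have
\[
\EE[o_x\cdot o_y]-\EE[o^X_x\cdot o^X_y]=\EE\big[(o_x^{X\cup\{y\}}-o_x^X)\cdot o_y\big].
\]
By the Cauchy--Schwarz inequality and the orthogonality of martingale increments, for every $y$,
\begin{equation}\label{eq:round}
|B|^{-1}\sum_{x\in B}\big|\EE[o_x\cdot o_y]-\EE[o^X_x\cdot o^X_y]\big|^2\le C\big(\Psi(X\cup\{y\})-\Psi(X)\big)\le C/n .
\end{equation}

Now measure only the sites of $X$. Let $j$ label the outcomes and let $p_j$ be their probabilities. Let $\rho_j$ be the conditional state on $B\setminus X$, tensored with the maximally mixed state on $X$. The conditional states average to $\rho|_{B\setminus X}$. Thus only the terms $\Phi_S$ that meet $X$ change their mean, which gives the second bound in \eqref{eq:cond1}. There are at most $(\nu q)^n$ outcomes, so
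\[
\sum_jp_j\mathsf S(\rho_j)\ge\mathsf S(\rho|_{B\setminus X})-n\log(\nu q)\ge\mathsf S(\rho)-n\log q-n\log(\nu q).
\]
This gives the first bound.

For $x\notin X$, the value of $o^X_x$ on the outcome $j$ is $m_j(x)$. So for distinct $x,y\notin X$, the difference in \eqref{eq:round} is $D(x,y)$. The remaining pairs form a fraction at most $3n/|B|\le12/n$ of all pairs, and $D$ is bounded. This proves \eqref{eq:cond2}.
\end{proof}

Let $\tau:\ZZ^d\to B$ be the folding map. In each coordinate it is $2\ell$-periodic, equals the identity on $\{1,\dots,\ell\}$, and satisfies $\tau(1-x)=\tau(x)$. Define
\[
\mathcal G_\ell=\frac1{|B|}\sum_{x\in B}\sum_{y\notin B}J(x-y)\big[g(x-\tau y)-g(x-y)\big].
\]
This is twice the energy per site gained by replacing the outside of $B$ with mirror images. The next lemma shows that there is no loss at any momentum.

\begin{lemma}\label{lem:jensen}
For every translation invariant state,
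\[
\mathcal G_\ell\ge c\,\ell^{-s}\mu_\omega\big(\{1/(2\ell)<|k|_\infty\le1/\ell\}\big).
\]
\end{lemma}

\begin{proof}
We use $J(z)=\Gamma(\alpha/2)^{-1}\int_0^\infty t^{\alpha/2-1}e^{-t|z|^2}dt$. By Jacobi's triple product, $\sum_{z\in\ZZ}e^{-tz^2}e^{\ii kz}=\vartheta_t(\cos k)$, where
\[
\vartheta_t(v)=\prod_{j\ge1}(1-e^{-2jt})\big(1+2e^{-(2j-1)t}v+e^{-(4j-2)t}\big).
\]
Each factor is positive, increasing and affine on $[-1,1]$. Hence $\vartheta_t$ is positive, increasing and convex there.

For each $t$ we may add the terms with $y\in B$ to $\mathcal G_\ell$, since they vanish. The Gaussian factorizes over coordinates, and we obtain
\begin{equation}\label{eq:G}
\mathcal G_\ell=\frac1{\Gamma(\alpha/2)}\int_0^\infty dt\,t^{\alpha/2-1}\int d\mu_\omega(k)\Big[\prod_{i=1}^d\Theta_t(k_i)-\prod_{i=1}^d\vartheta_t(\cos k_i)\Big],
\end{equation}
where, in one dimension,
\[
\Theta_t(k)=\frac1\ell\sum_{x=1}^\ell\sum_{y\in\ZZ}e^{-t(x-y)^2}e^{\ii k(x-\tau y)} .
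\]

The functions $\psi_j(x)=\cos(\pi j(x-\frac12)/\ell)$, $0\le j<\ell$, form an orthogonal basis on $\{1,\dots,\ell\}$. They satisfy $\psi_j\circ\tau=\psi_j$ on $\ZZ$. Convolution with an even kernel multiplies $\psi_j$ by the Fourier transform of that kernel at $\pi j/\ell$. Let $c_j(k)$ be the squared moduli of the coefficients of the unit vector $\ell^{-1/2}e^{-\ii kx}$ in the normalized basis. Then $\sum_jc_j=1$ and
\[
\Theta_t(k)=\sum_jc_j(k)\,\vartheta_t\big(\cos(\pi j/\ell)\big).
\]
The same computation for the kernel $\frac12(\delta_1+\delta_{-1})$ gives
\[
\sum_jc_j(k)\cos(\pi j/\ell)=\frac{(\ell-1)\cos k+1}{\ell}\ge\cos k .
\]
By Jensen's inequality and monotonicity, $\Theta_t(k)\ge\vartheta_t(\cos k)$. So the bracket in \eqref{eq:G} is nonnegative for all $t$ and $k$.

Now let $1/(2\ell)<|k|_\infty\le1/\ell$. For every $i$,
\[
c_0(k_i)=\Big|\ell^{-1}\sum_{x=1}^\ell e^{\ii k_ix}\Big|^2\ge1-\frac{\ell^2k_i^2}{12}\ge\frac{11}{12},
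\]
so $\Theta_t(k_i)\ge\frac{11}{12}\vartheta_t(1)$. Poisson summation gives $\vartheta_t(\cos k_i)=\sqrt{\pi/t}\sum_ne^{-(k_i+2\pi n)^2/4t}$, and in particular $\vartheta_t(1)\ge\sqrt{\pi/t}$. For a coordinate with $|k_i|>1/(2\ell)$, and $t\le t_0\ell^{-2}$, it also gives
\[
\frac{\vartheta_t(\cos k_i)}{\vartheta_t(1)}\le\sum_{n\in\ZZ}e^{-(1+|n|)^2/(16t_0)}\le\frac12\Big(\frac{11}{12}\Big)^d
\]
if $t_0=t_0(d)$ is small. For these $t$ and $k$ the bracket is therefore at least $c\,t^{-d/2}$. Since $\int_0^{t_0\ell^{-2}}t^{s/2-1}dt=c\,\ell^{-s}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ir}]
Apply Lemma \ref{lem:cond} with $n=\lceil\ell^{(d-s)/2}\rceil$. Tile $\ZZ^d$ by translates of $B$. On each tile, $\tau$ is a composition of a translation and coordinate reflections. Let $\omega_j$ be the product over tiles of the copies of $\rho_j$ pulled back by $\tau$. This state is periodic. Its average over translations, $\bar\omega_j$, has entropy density $\mathsf S(\rho_j)/|B|$.

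Both $\Phi$ and $\omega_j$ are invariant under reflections in the faces of the tiles, so the energy density can be computed in the single tile $B$:
\[
|B|\,e(\bar\omega_j)=\sum_{x\in B}\sum_{S\ni x}|S|^{-1}\omega_j(\Phi_S).
\]
The terms of $V$ that are not contained in $B$ contribute at most $2d|B|\,b_\ell(V)$ in absolute value. Different tiles are independent. Therefore
\[
e(\bar\omega_j)=\frac{\Tr\rho_j\Phi_B}{|B|}-\frac1{2|B|}\sum_{x\in B,\,y\notin B}J(x-y)\,m_j(x)\cdot m_j(\tau y)+O(b_\ell(V)),
\]
and in the same way
\[
e(\omega)=\frac{\Tr\rho\Phi_B}{|B|}-\frac1{2|B|}\sum_{x\in B,\,y\notin B}J(x-y)\,g(x-y)+O(b_\ell(V)).
\]
We now use $f(\omega)\le\sum_jp_jf(\bar\omega_j)$, together with $\mathsf s(\omega)\le\mathsf S(\rho)/|B|$ and \eqref{eq:cond1}. This gives
\begin{equation}\label{eq:var}
\mathcal G_\ell\le Cb_\ell(V)+C(1+\|V\|_0+T\log q)\frac n{|B|}+\mathcal E,
\end{equation}
where
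\[
\mathcal E=\frac1{|B|}\sum_{x\in B,\,y\notin B}J(x-y)\,|D(x,\tau y)| .
\]

To bound $\mathcal E$, fix $0<r\le\ell$. For each $z$, at most $C\ell^{d-1}|z|$ of the pairs have $y-x=z$. The pairs with $|x-y|\le r$ thus contribute at most $Cr^{1-s}/\ell$. Next, each tile contains exactly one preimage of a given $x'\in B$. Hence
\[
\sum_{y:\ \tau y=x',\ |x-y|>r}J(x-y)\le Cr^{-\alpha}.
\]
By \eqref{eq:cond2}, the pairs with $|x-y|>r$ contribute at most $Cr^{-\alpha}\ell^dn^{-1/2}$. Choosing $r=\ell\,n^{-1/(2d+2)}$, we find
\[
\ell^s\mathcal E\le C\big[(r/\ell)^{1-s}+(\ell/r)^{\alpha}n^{-1/2}\big]\le Cn^{-\frac{1-s}{2d+2}}\le C\ell^{-\gamma}.
\]
Also $\ell^sn/|B|\le2\ell^{-\gamma}$. The proposition follows from \eqref{eq:var} and Lemma \ref{lem:jensen}.
\end{proof}

\subsection{Ground states of the XY chain}

For the spin-$\frac12$ XY chain we need order in every translation invariant ground state. We follow the method of Kennedy, Lieb and Shastry \cite{KLS}, and add a comparison argument that covers all ground states. This is the only place where reflection positivity is used, and it is used only for the unperturbed model.

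Let $K(r)=\int_0^\infty w(t)e^{-t|r|}dt$ for $r\in\ZZ\setminus\{0\}$, with $w\ge0$ and $\sum_{r\ne0}K(r)=1$. Put $\hat K(k)=\sum_{r\ne0}K(r)\cos kr$. On a ring of even length $L$, let $K_L(r)=\sum_nK(r+nL)$ and
\[
H_L=-\sum_{\{x,y\}}K_L(x-y)(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y).
\]
The kernel $K_L$ is reflection positive, and $H_L$ is built from real matrices after an on-site rotation. \emph{Gaussian domination} \cite{DLS,FILS} (see also \cite{BU}) then states the following. If $k\ne0$ is a momentum of the ring and $\phi_x$ is a real multiple of $\cos kx$, then
\begin{equation}\label{eq:gd}
\min\operatorname{spec}\Big(H_L-\sum_x\phi_x\sigma^1_x\Big)\ge\min\operatorname{spec}H_L-\frac{\sum_x\phi_x^2}{2(1-\hat K(k))} .
\end{equation}

\begin{lemma}\label{lem:xy}
Let $d=1$, $1<\alpha<2$ and $O=(\sigma^1,\sigma^2)$. Then $\mathsf Q(\Phi^O,0)\ge1/40$.
\end{lemma}

\begin{proof}
\emph{Step 1: order on the ring.} Let $K$ be as above, with $1-\hat K(k)\ge c|k|^s$. Let $\langle\cdot\rangle$ be the zero temperature Gibbs state of $H_L$, and let $E_0$ be its energy. Put
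\[
\hat g(k)=\sum_re^{-\ii kr}\langle\sigma^1_0\sigma^1_r\rangle,\qquad \mathsf e=\sum_{r\ne0}K_L(r)\langle\sigma^1_0\sigma^1_r\rangle,
\]
with sums over the ring. By $U(1)$ invariance, $E_0=-L\mathsf e$. A product trial state shows that $\mathsf e\ge\frac12-o(1)$ as $L\to\infty$.

Rotate $(\sigma^1,\sigma^2,\sigma^3)$ into $(\sigma^3,\sigma^1,\sigma^2)$. In the rotated basis the Gibbs state has nonnegative entries, and the entries of $\sigma^1_x\sigma^1_y$ are the moduli of those of $\sigma^2_x\sigma^2_y$. In the original basis this gives $|\langle\sigma^3_x\sigma^3_y\rangle|\le\langle\sigma^2_x\sigma^2_y\rangle$.

Let $A=\sum_x\phi_x\sigma^1_x$, with $\phi$ as in \eqref{eq:gd} and $\sum_x\phi_x^2=1$. Apply \eqref{eq:gd} to small multiples of $\phi$. Perturbation theory shows that $A$ has no matrix elements between ground states, and that
\[
\langle A(H_L-E_0)^{-1}A\rangle\le\frac1{2(1-\hat K(k))}.
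\]
Computing the double commutator, we also find
\[
\langle A(H_L-E_0)A\rangle=\sum_{\{x,y\}}K_L(x-y)\big[2(\phi_x^2+\phi_y^2)\langle\sigma^2_x\sigma^2_y\rangle-4\phi_x\phi_y\langle\sigma^3_x\sigma^3_y\rangle\big]\le4\mathsf e .
\]
By the Cauchy--Schwarz inequality, $\hat g(k)=\langle A^2\rangle\le(2\mathsf e/(1-\hat K(k)))^{1/2}$ for $k\neq0$. The sum rule $L^{-1}\sum_k\hat K(k)\hat g(k)=\mathsf e+o(1)$ now yields
\[
\frac{\hat g(0)}L\ge\mathsf e-\sqrt{2\mathsf e}\,I(K)-o(1),\qquad I(K)=\int_{-\pi}^\pi\frac{\max\{\hat K(k),0\}}{\sqrt{1-\hat K(k)}}\,\frac{dk}{2\pi}.
\]
Suppose that $I(K)<\frac12$. Then the right side increases with $\mathsf e$ in the relevant range, so $\liminf\hat g(0)/L\ge\frac12-I(K)$. A weak limit of these states is a translation invariant ground state for the kernel $K$, and it has
\begin{equation}\label{eq:ring}
\mu(\{0\})\ge1-2I(K).
\end{equation}

\emph{Step 2: the integral.} Let $K^{(\alpha)}(r)=|r|^{-\alpha}/(2\zeta(\alpha))$. For $k=\pi v$ with $0\le v\le1$, one has $\hat K^{(2)}(k)=1-3v+\frac32v^2$. The substitution $1-v=\cos\varphi$ gives
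\[
I(K^{(2)})=\frac{\sqrt2+\arctan\sqrt2}{2\sqrt6}<0.484 .
\]
We claim that $I(K^{(\alpha)})\le I(K^{(2)})$. Suppose that $k\ne0$ and $b=\hat K^{(\alpha)}(k)>0$. Put $\psi(t)=\sum_{r\ge1}e^{-tr}(\cos kr-b)$, so that $\int_0^\infty t^{\alpha-1}\psi(t)\,dt=0$. With $v=e^{-t}$, the sign of $\psi(t)$ is that of
\[
(1-v)(\cos k-v)-b(1-2v\cos k+v^2).
\]
This quadratic is convex, because $b<1$, and it is negative at $v=1$. So there is $t_*$ such that $\psi<0$ for $t<t_*$ and $\psi>0$ for $t>t_*$. Hence
\[
\int_0^\infty t\,\psi(t)\,dt=\int_0^\infty(t^{2-\alpha}-t_*^{2-\alpha})\,t^{\alpha-1}\psi(t)\,dt\ge0 .
\]
This says that $\hat K^{(2)}(k)\ge b$, which proves the claim.

\emph{Step 3: all ground states.} Fix $t_0>0$ and put
\[
J'(r)=\Gamma(\alpha)^{-1}\int_0^{t_0}t^{\alpha-1}e^{-t|r|}dt,\qquad r\in\ZZ .
\]
Its Fourier transform $\hat J'$ is nonnegative. For $0<\eta<1$, the kernel $J-\eta J'$ on $r\ne0$ is, after normalization, of the type considered in Step 1. By dominated convergence, its integral $I$ tends to $I(K^{(\alpha)})$ as $\eta\to0$. For small $\eta$, \eqref{eq:ring} thus gives a ground state $\omega_\eta$ for this kernel with $\mu_{\omega_\eta}(\{0\})\ge1/40$.

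Let $\omega$ be any translation invariant ground state for $J$. Use each of $\omega$ and $\omega_\eta$ as a trial state for the other, and add the two inequalities. Both spectral measures have total mass $2$, so the term $r=0$ cancels, and we get
\[
\int\hat J'\,d\mu_\omega\ge\int\hat J'\,d\mu_{\omega_\eta}\ge\frac{\hat J'(0)}{40}.
\]
As $t_0\to0$, the ratio $\hat J'(k)/\hat J'(0)$ converges boundedly to the indicator of $\{0\}$. Hence $\mu_\omega(\{0\})\ge1/40$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:order}]
For Item (i), write $\mathsf Q=\mathsf Q(\Phi,T)$. Let $\omega'$ be an equilibrium state of $\Phi+W$ at temperature $T'$, where $|W|_s\le\delta$, $|T'-T|\le\delta$ and $\delta\le1$. Sum Proposition \ref{prop:ir} over $\ell=2^j$ with $j\ge j_0$. By \eqref{eq:dyadic}, we can fix $j_0$, independently of $W$, $T'$ and $\delta$, such that
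\begin{equation}\label{eq:tail}
\mu_{\omega'}(\{0<|k|_\infty\le2^{-j_0}\})\le\mathsf Q/8+C\delta .
\end{equation}
Let $\chi$ be a continuous function supported in $\{|k|_\infty\le2^{-j_0}\}$, with $0\le\chi\le1$ and $\chi(0)=1$. The map $\omega\mapsto\int\chi\,d\mu_\omega$ is weak-$*$ continuous. It is at least $\mathsf Q$ on the equilibrium states of $\Phi$ at temperature $T$.

As $\delta\to0$, the free energy functionals converge uniformly to $f$, which is lower semicontinuous. So every limit point of the states $\omega'$ is an equilibrium state of $\Phi$ at temperature $T$. By compactness, $\int\chi\,d\mu_{\omega'}\ge3\mathsf Q/4$ for all such $\omega'$ once $\delta$ is small. Subtracting \eqref{eq:tail} gives $\mu_{\omega'}(\{0\})\ge\mathsf Q/2$.

We turn to Item (ii). In cases (a) and (b), a polarized product state maximizes every $O_x\cdot O_y$. Every ground state therefore has $g(x)=1$, respectively $g(x)=\mathsf j^2$, for all $x\ne0$. This value is then $\mu_\omega(\{0\})$.

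In case (c), comparison with a polarized state gives $\int\hat J\,d\mu_\omega\ge\hat J(0)$ for every ground state. The total mass of $\mu_\omega$ is thus at least $1$, and it is at most $1+1/\mathsf j$. Consequently
\[
\int(\hat J(0)-\hat J)\,d\mu_\omega\le\hat J(0)/\mathsf j .
\]
At $T=0$, Proposition \ref{prop:ir} is uniform in $\mathsf j$. So there is $j_0$, independent of $\mathsf j$, with $\mu_\omega(\{0<|k|_\infty\le2^{-j_0}\})\le\frac14$. Since $\hat J(k)<\hat J(0)$ for $k\ne0$, the mass of $\{|k|_\infty>2^{-j_0}\}$ is at most $\frac14$ for large $\mathsf j$. Hence $\mu_\omega(\{0\})\ge\frac12$.

Case (d) is Lemma \ref{lem:xy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $P(t)=e^{\ii Nt}Pe^{-\ii Nt}$. This family is $2\pi$-periodic, and its propagator is $U(t)=e^{\ii Nt}e^{-\ii Ht}$. Take $\delta$ from Theorem \ref{thm:order}(i) for $\Phi=\bar P$, and apply Lemma \ref{lem:nf}. Write $Y=Y(0)$, set $\mathcal N=Y^*NY$, and define $\mathcal Z$ by \eqref{eq:Z}.

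By Lemma \ref{lem:nf}(iv), every $Z_S$ commutes with $N$, and $Y(t)=e^{\ii Nt}Ye^{-\ii Nt}$. Differentiating $Y(t)U(t)Y^*=e^{\ii Nt}Ye^{-\ii Ht}Y^*$ at $t=0$ gives
\[
YHY^*=N+\varepsilon Z_\Lambda+\varepsilon R(0)_\Lambda .
\]
Item (i) now follows from Lemma \ref{lem:nf}(ii) and (iii).

For Item (ii), Theorem \ref{thm:order}(i) gives $\mathsf Q(Z,T)\ge\frac12\mathsf Q(\bar P,T)=:4\nu m_0^2$. An ergodic equilibrium state $\omega$ of $Z$ therefore has $|\omega(O^a_0)|\ge2m_0$ for some $a$. Conjugation by $e^{\ii N\theta}$ preserves $Z$ and reverses $O^a$, so we may assume that $\omega(O^a_0)\ge2m_0$. Let $f_\Lambda(h)$ be the free energy per site of $Z_\Lambda-hM$. Using $\omega$ as a trial state, we get
\[
\lim_{L\to\infty}f_\Lambda(h)\le\lim_{L\to\infty}f_\Lambda(0)-2m_0h .
\]
By Lemma \ref{lem:nf}(iii), the free energy per site of $\mathcal Z-hM$ is at most $f_\Lambda(h)+C\varepsilon h$. It also equals
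\[
F(\rho_h)-h|\Lambda|^{-1}\Tr\rho_hM\ge f_\Lambda(0)-h|\Lambda|^{-1}\Tr\rho_hM .
\]
So the left side of \eqref{eq:ssb} is at least $2m_0-C\varepsilon$, which exceeds $m_0$ for small $\varepsilon$.

For Item (iii), compare $\rho_h$ with $\rho_0$ in the variational principle for $\mathcal Z-hM$. This gives $\Delta(\rho_h)\le2h\|O^a\|_\op\le Ce^{-c/\varepsilon}$ in every volume. For fixed $t$, the interaction $A'=e^{\ii Nt}Ae^{-\ii Nt}$ has the same norms as $A$, and
\[
e^{\ii Ht}A_\Lambda e^{-\ii Ht}=U(t)^*A'_\Lambda U(t).
\]
Apply Lemma \ref{lem:stat} to $A'$. The last factor in its bound is at most $C$ when $|t|\le e^{c/(3\varepsilon)}$, which proves Item (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:floquet}]
Extend the drive to all times by $P(t+\pi)=uP(t)u$. It is then $2\pi$-periodic with average $\bar P$, and $U_F^n=u^nU(n\pi)$. Choose $\delta$, $Z$ and $\mathcal Z$ as in the previous proof. By Lemma \ref{lem:nf}(iv), every $Z_S$ commutes with $u$. The proof of \eqref{eq:ssb} therefore applies with $u$ in place of $e^{\ii N\theta}$. Finally,
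\[
U_F^{-n}MU_F^n=(-1)^nU(n\pi)^*MU(n\pi),
\]
and Lemma \ref{lem:stat}, with $\Delta(\rho_h)\le Ce^{-c/\varepsilon}$, completes the proof.
\end{proof}

\end{document}
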